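\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator{\In}{In}

\title{Countable invariants for structures on the arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Hjorth: the orbit equivalence relation of every Borel action of the homeomorphism group of the unit interval is classifiable by countable structures. In particular, the arc equipped with any countable family of closed relations is determined, up to topological isomorphism, by a countable structure computed from it in a Borel way. The same holds for the circle and for all finite graphs. The invariant is an algebra of regular open relations on the arc, chosen so that its abstract isomorphisms are induced by homeomorphisms.
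\end{abstract}

\maketitle

\section{Introduction}

A compact metrizable space with closed relations is usually an uncountable object, but it can be described by countable data: a basis, a sequence of finite covers, or a dense set of points. Model theory applies to such descriptions, so it matters whether they can be chosen canonically. For zero-dimensional spaces, Stone duality makes the choice for us. For connected spaces there is no obvious choice.

Malicki \cite{Ma}, building on a duality of Barto\v s, Bice and Vignati \cite{BaBiVi}, developed a logic in which compact structures, presented by families of finite covers called co-valuations, take the place of countable models. There are two notions of sameness in his setting. An isomorphism respects the chosen covers. A topological isomorphism is just a homeomorphism preserving the relations. For Fra\"iss\'e limits, such as the arc and the ordered arc, he reconciles the two by singling out an atomic presentation. This treats one structure at a time, and does not cover the arc with arbitrary closed relations. One would like an explicit procedure that turns topological isomorphism into isomorphism of countable objects for all such structures at once.

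Descriptive set theory makes this request precise. An equivalence relation $E$ on a standard Borel space is \emph{classifiable by countable structures} if there is a Borel map $z\mapsto M(z)$, into the space of structures on $\NN$ in some countable signature, such that $zEz'$ iff $M(z)\cong M(z')$. For general compact spaces there is no such map: homeomorphism is a complete orbit equivalence relation, by Zielinski \cite{Zi} (see \cite{RoZi} for compact structures). Fixing the space does not help in dimension two. Hjorth \cite{Hj} showed that conjugacy of homeomorphisms of the square is not classifiable by countable structures, and Peng \cite{Pe} proved the same for topological conjugacy of diffeomorphisms of any manifold of dimension at least two.

On the arc the known results point the other way. Hjorth \cite{Hj} classified closed subsets, and increasing homeomorphisms, of $[0,1]$ by countable structures. He conjectured that \emph{every} continuous action of $\Homeo([0,1])$ on a Polish space can be so classified. Bruin and Vejnar \cite{BrVe} discuss the conjecture, and confirm it for conjugacy of continuous interval maps. Hevessy and Vejnar \cite{HeVe} showed that classifiability fails for natural dense subgroups, such as the diffeomorphisms. To our knowledge, the conjecture itself has remained open. We prove it.

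\begin{theorem*}
The orbit equivalence relation of every Borel action of the group $\Homeo([0,1])$ on a standard Borel space is classifiable by countable structures.
\end{theorem*}

The result passes to homeomorphism groups of finite graphs, to their closed subgroups, and to quotients of these (Corollary \ref{co:Graphs}). So none of these groups acts turbulently. Topological isomorphism of compact structures on a finite graph is classifiable by countable structures in every countable signature, and so is conjugacy of actions of any countable semigroup on it (Corollary \ref{co:Compact}).

We regard a point $z$ of the acted-upon space as a sequence of regular open relations on the arc, and enlarge it, equivariantly, to a countable algebra of relations. The invariant is the isomorphism type of this algebra. To recover a homeomorphism from an abstract isomorphism we go back and forth, adding generic points as parameters. Two difficulties arise.

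The first is that a parameter creates new distinguished points, which have to be named in advance. We show that any equivariant countable family of relations depending on parameters consists, generically, of fibers of an equivariant countable family that needs no parameters (Theorem \ref{th:Naming}).

The second is that an abstract isomorphism cannot see whether a Dedekind cut of the named points is filled by a point or by a whole interval. Naming the endpoints of such intervals may produce new cuts, and one could expect the process to take uncountably many steps. We show that it stops after one (Theorem \ref{th:Tight}). The reason is that a hidden interval carries no structure except its order, and intervals of this kind can be recognized beforehand. After this step, every abstract isomorphism is induced by a homeomorphism (Theorem \ref{th:Induced}).

Several ideas are borrowed. Section 3 uses the method of Vaught transforms \cite{Va,BeKe}, and branch points of non-Hausdorff one-manifolds in the style of Haefliger and Reeb \cite{HaRe}. Our algebras are a variant of the polyadic algebras of Halmos \cite{Ha}. Canonical countable sets of points attached to an interval map appear in \cite{Hj,BrVe}. The analysis of definable functions is modelled on o-minimality, namely on the monotonicity theorem \cite{PiSt} and the distinction between trivial and non-trivial points \cite{PeSt}, although no results of that theory are used.

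Section 2 fixes notation and replaces an arbitrary action by an action on relations. Section 3 contains the naming theorem. In Section 4 we construct the algebras and study their definable functions. Section 5 proves the main theorem and its corollaries.

\section{Relations}

Throughout, $I=(0,1)$, and $G$ is the Polish group of increasing homeomorphisms of $[0,1]$. An \emph{interval} is a non-empty open subinterval of $I$, and a \emph{box} is a product of intervals. For an open $U\subseteq I$, we write $E(U)\subseteq[0,1]$ for the countable set of endpoints of components of $U$. A \emph{Borel $G$-space} is a standard Borel space with a Borel action of $G$.

``For generic $x$'' means ``for comeagerly many $x$''. We use four classical facts, usually without comment; see \cite[8.38, 8.41, 16.1, 18.10]{Ke}.
\begin{itemize}
\item A Borel map between Polish spaces is continuous on a comeager set.
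\item A Borel subset of a product of two Polish spaces is comeager iff its generic section is (Kuratowski--Ulam).
\item The quantifier ``for generic $x$ in an open set'' preserves Borelness.
\item A Borel set with countable sections is a countable union of graphs of partial Borel functions (Lusin--Novikov).
\end{itemize}

Let $\cR_n$ be the Boolean algebra of regular open subsets of $I^n$. For a Borel $P\subseteq I^n$, let $[P]\in\cR_n$ be the regular open set that differs from $P$ by a meager set. Coding $R\in\cR_n$ by the set of rational boxes it contains makes $\cR_n$ a standard Borel space. If $P\subseteq W\times I^n$ is Borel, then $w\mapsto[P_w]$ is Borel. In particular, $\cR_n$ is a Borel $G$-space under the diagonal action.

For $R\in\cR_{n+k}$ and $\bar t\in I^n$, the \emph{fiber} of $R$ at $\bar t$ is
\[R_{\bar t}=[\{\bar y:(\bar t,\bar y)\in R\}]\in\cR_k.\]
The map $(R,\bar t)\mapsto R_{\bar t}$ is Borel and equivariant. By the Kuratowski--Ulam theorem, $R$ is determined by its generic fibers, $(R_{\bar t})_{\bar u}=R_{\bar t\bar u}$ for generic $(\bar t,\bar u)$, and every Borel map $I^n\to\cR_k$ is generically of the form $\bar t\mapsto R_{\bar t}$.

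\begin{proposition}
\label{pr:Coding}
For every Borel $G$-space $Z$, there are Borel equivariant maps $R^k:Z\to\cR_{n_k}$, $k\in\NN$, that separate the points of $Z$.
\end{proposition}

\begin{proof}
By \cite[Theorem 5.2.1]{BeKe}, we can assume that $Z$ is Polish and the action is continuous. For a basic open $U\subseteq Z$, and a strictly increasing tuple $\bar q\in I^n$ of rationals, put
\[R^{U,\bar q}(z)=[\{g\bar q: g\in G,\ g^{-1}z\in U\}].\]
Since $g\mapsto g\bar q$ is an open map into $I^n$, the set $\{(z,g\bar q):g^{-1}z\in U\}$ is open. Hence $R^{U,\bar q}$ is Borel, and it is clearly equivariant.

Let $z\neq z'$. Choose a basic $U\ni z$, and a neighborhood $N$ of the identity, such that $g^{-1}z'\notin U$ for $g\in N$. Elements of $G$ are monotone, so for a fine enough grid $\bar q$ there is a box $B\ni\bar q$ such that $g\bar q\in B$ implies $g\in N$. Then $R^{U,\bar q}(z)$ contains $\bar q$, while $R^{U,\bar q}(z')$ misses $B$.
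\end{proof}

Let $W$, $Y$ be Borel $G$-spaces. An \emph{assignment} from $W$ to $Y$ is a $G$-invariant Borel set $A\subseteq W\times Y$ whose sections $A(w)$ are countable. Thus $A(gw)=gA(w)$, and $A(w)$ can be enumerated by Borel functions of $w$, although usually not by equivariant ones. Assignments are closed under countable unions, and under applying Borel equivariant operations, or other assignments, to finite tuples of their values.

\section{Naming relations that depend on parameters}

Fix a Borel $G$-space $W$, and an assignment $A$ from $W\times I$ to $\cR_k$. We want to cover the countable sets $A(w,s)$, $s\in I$, by countably many sections in an equivariant way. First we find a canonical class of germs of sections, and then a canonical countable set of representatives.

\subsection{Admissible sections}
We can assume that $\emptyset\in A(w,s)$ for all $w$, $s$. Fix Borel maps $a_i:W\to\cR_k$ with $A(w,\frac12)=\{a_i(w):i\in\NN\}$. For $g\in G$, put
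\[p(g)=g(\tfrac12),\qquad \alpha^w_i(g)=g\,a_i(g^{-1}w).\]
Then, for all $g,h\in G$,
\begin{equation}
\label{eq:Alpha}
A(w,p(g))=\{\alpha^w_i(g):i\in\NN\},\qquad \alpha^{hw}_i(hg)=h\,\alpha^w_i(g).
\end{equation}
Let $H=p^{-1}(\frac12)$. Let $\lambda_s\in G$ send $\frac12$ to $s$, and be affine on both halves of $[0,1]$. The homeomorphism $(s,h)\mapsto\lambda_sh$ identifies $I\times H$ with $G$, and turns $p$ into the first projection. Fix a countable base of $G$ consisting of sets $J\times O$, where $J$ runs through the rational intervals, and $O$ through a base of $H$.

A \emph{section} is a pair $(J,R)$, where $J$ is an interval, called its domain, and $R\in\cR_{k+1}$ is contained in $J\times I^k$. Sections $(J,R)$, $(J',R')$ \emph{agree} on an open $U\subseteq J\cap J'$ if $R\cap(U\times I^k)=R'\cap(U\times I^k)$. There is a largest open set on which they agree. Sections that agree on their common domains can be glued, provided that the union of the domains is an interval.

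Call $(J,R)$ \emph{elementary} for $w$ if there are $i\in\NN$, and an open $N\subseteq G$ with $p(N)=J$, such that
\[\alpha^w_i(g)=R_{p(g)}\quad\text{for generic }g\in N.\]
The pair $(i,N)$ determines the section. Let $\cE(w)$ be the countable family of elementary sections that come from basic sets $N$. It has a Borel enumeration: for $N=J\times O$, the only candidate is
\[R=[\{(s,\bar y): s\in J,\text{ and }\bar y\in\alpha^w_i(\lambda_sh)\text{ for generic }h\in O\}],\]
and it is a Borel condition that it works.

Call a section \emph{admissible} for $w$ if, near every point of its domain, it agrees with an elementary section. It is equivalent to require this with members of $\cE(w)$, because $N$ is a union of basic sets. The family $\cE(w)$ need not be equivariant. However, by \eqref{eq:Alpha}, $h\in G$ maps sections elementary for $w$ to sections elementary for $hw$, so admissibility is equivariant.

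\begin{lemma}
\label{le:Cover}
For every $w\in W$ and generic $s\in I$, each element of $A(w,s)$ is equal to $R_s$ for some $(J,R)\in\cE(w)$ with $s\in J$.
\end{lemma}

\begin{proof}
For $i\in\NN$ and basic $O\subseteq H$, let $P_{i,O}$ be the set of $s$ such that $h\mapsto\alpha^w_i(\lambda_sh)$ is constant on a comeager subset of $O$, and let $\beta_{i,O}(s)$ be the constant. These are Borel. If $P_{i,O}$ is comeager in a rational interval $J$, there is a section $(J,R)$ with $R_s=\beta_{i,O}(s)$ for generic $s\in J$. By the Kuratowski--Ulam theorem, it belongs to $\cE(w)$. There are countably many triples $(i,O,J)$, so a generic $s$ has the following property: whenever $s\in P_{i,O}$, there is $(J,R)\in\cE(w)$ with $s\in J$ and $R_s=\beta_{i,O}(s)$.

Now let $a\in A(w,s)$. By \eqref{eq:Alpha}, the sets $\{h:\alpha^w_i(\lambda_sh)=a\}$, $i\in\NN$, cover $H$. One of them is comeager in some basic $O$, and then $s\in P_{i,O}$ and $a=\beta_{i,O}(s)$.
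\end{proof}

\subsection{The naming theorem}

\begin{theorem}
\label{th:Naming}
Let $W$ be a Borel $G$-space, and let $A$ be an assignment from $W\times I^n$ to $\cR_k$. There is an assignment $A^+$ from $W$ to $\cR_{n+k}$ such that, for every $w\in W$ and generic $\bar t\in I^n$,
\[A(w,\bar t)\subseteq\{R_{\bar t}:R\in A^+(w)\}.\]
\end{theorem}

\begin{proof}
It is enough to treat $n=1$. The general case follows by induction, applying this case to the $G$-space $W\times I^{n-1}$.

Call $s\in I$ a \emph{branch point} for $w$ if two admissible sections, both defined at $s$, agree on a one-sided neighborhood of $s$, but on no two-sided one. Let $P(w)$ be the set of branch points. It is equivariant, because admissibility is. The two sections can be taken from $\cE(w)$, and then $s$ is an endpoint of a component of the set on which they agree. Hence $P$ is an assignment.

We select admissible sections of two kinds.

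\begin{enumerate}
\item For $d<d'$ in $P(w)$, the restrictions to $(d,d')$ of admissible sections whose domain contains $[d,d']$.
\item For each component $J$ of $I\setminus\overline{P(w)}$, the maximal admissible sections with domain contained in $J$.
\end{enumerate}

By compactness of $[d,d']$, a section of the first kind is obtained by gluing finitely many members of $\cE(w)$, restricted to rational intervals, and restricting the result to $(d,d')$. So there are countably many of them, and they have a Borel enumeration.

Let $J$ be as in (2). If two admissible sections with domains in $J$ agree on some interval, then they agree on the whole intersection of their domains. Otherwise a component of the set on which they agree would have an endpoint in this intersection, and that would be a branch point. Hence each member of $\cE(w)$ whose domain meets $J$, once restricted to $J$, extends to a unique section of the second kind, namely the union of all finite gluings as above that lie over $J$ and agree with it on some interval. Every section of the second kind arises in this way. So these, too, form a countable family with a Borel enumeration.

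Both families are defined in terms of admissibility and the order only, so they are equivariant. Let $A^+(w)$ be the set of all $R$ such that some $(J,R)$ belongs to one of them. Then $A^+$ is an assignment.

A generic $s$ lies either outside $\overline{P(w)}$ or in its interior. In both cases, every member of $\cE(w)$ defined at $s$ agrees near $s$ with a selected section: of the second kind in the former case, and of the first kind in the latter. Lemma \ref{le:Cover} finishes the proof.
\end{proof}

\section{Algebras of definable relations}

\subsection{Closed algebras}
An \emph{algebra} is a sequence $\cB=(\cB_n)_{n\in\NN}$ of countable Boolean subalgebras $\cB_n\subseteq\cR_n$ that contains the relation $x<y$, and is closed under permuting variables, adding a dummy variable, and the projection
\[\exists R=[\{\bar x:(\bar x,y)\in R\text{ for some }y\}].\]
Thus we can define new members of $\cB$ by first-order formulas, working modulo meager sets and reading $\exists$ as ``for non-meagerly many'', as long as no variable is repeated within an atomic formula.

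For $\bar t\in I^m$, put $\cB(\bar t)_n=\{R_{\bar t}:R\in\cB_{m+n}\}$. All the operations commute with taking generic fibers. So, for generic $\bar t$ and $\bar u$, $\cB(\bar t)$ is an algebra containing $\cB$ and the intervals $(0,t_i)$, and $\cB(\bar t)(\bar u)=\cB(\bar t\bar u)$.

For $S\in\cR_{n+1}$, let $f_S(\bar x)=\sup S_{\bar x}$, where $\sup\emptyset=0$. A Borel function $f:I^n\to[0,1]$ is \emph{definable} in $\cB$ if it is generically equal to $f_S$ for some $S\in\cB_{n+1}$. Equivalently, $[\{(\bar x,y):y<f(\bar x)\}]\in\cB_{n+1}$. The set of \emph{definable points} is
\[D(\cB)=\{\sup S:S\in\cB_1\}=\{d\in[0,1]:(0,d)\in\cB_1\}.\]
It is countable, and contains $0$ and $1$. When $\cB$ is clear from the context, we write $D$ for $D(\cB)$, and $D(\bar t)=\{f_S(\bar t):S\in\cB_{m+1}\}$ for the set of definable points of $\cB(\bar t)$.

Let $f:I\to[0,1]$ be Borel. Let $f^+(x)$ be the infimum of all $c$ such that $f\leq c$ generically near $x$, and define $f^-(x)$ dually. Then $f^+$ is upper semicontinuous, $f^-$ is lower semicontinuous, and $f^-=f=f^+$ generically. Let $U(f)$ be the union of all intervals on which $f$ is generically equal to a continuous function that is constant or strictly monotone. On each component of $U(f)$, the function $f^+$ is continuous, and either constant or strictly monotone. The set $\Sing(f)$ of \emph{singular points} of $f$ consists of
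\begin{enumerate}[(S1)]
\item the points of $E(U(f))$ and of $E(\{x\in U(f):f^+(x)\neq x\})$;
\item the points $x$ such that, for some $p<x<q$ in $I$, $x$ is the least point at which $f^+|_{[p,q]}$ attains its maximum, or the least point at which $f^-|_{[p,q]}$ attains its minimum;
\item the points $x$ such that $f^-(x)<f^+(x)$, and $f$ is generically equal to a monotone function near $x$.
\end{enumerate}
Rational intervals suffice in all these definitions. So $\Sing(f)$ is countable, and $S\mapsto\Sing(f_S)$ is an assignment from $\cR_2$ to $[0,1]$.

\begin{lemma}
\label{le:Monotone}
An interval disjoint from $\Sing(f)$ is contained in a component of $U(f)$.
\end{lemma}

\begin{proof}
Let $J$ be such an interval, and let $C\subseteq J$ be the comeager set on which $f^-=f=f^+$. If $f|_C$ is not monotone, there are $x_1<x_2<x_3$ in $C$ such that $f(x_2)$ is strictly above, or strictly below, both $f(x_1)$ and $f(x_3)$. By semicontinuity, $(x_1,x_3)$ then contains a point as in (S2). So $f|_C$ is monotone. By (S3), $f^+$ is continuous on $J$. A continuous monotone function is either strictly monotone or constant on some interval, so $J$ meets $U(f)$. Now apply (S1).
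\end{proof}

We call an algebra $\cB$ \emph{closed} if, for every $m\geq0$ and generic $\bar t\in I^m$, we have $\Sing(f)\subseteq D(\bar t)$ for all $f:I\to[0,1]$ definable in $\cB(\bar t)$. If $\cB$ is closed, then so is $\cB(\bar t)$ for generic $\bar t$. Applying (S1) to characteristic functions, we get $E(R)\subseteq D$ for every $R\in\cB_1$.

An \emph{assignment of algebras} on a Borel $G$-space $Z$ is a family of algebras $\cB^z$, $z\in Z$, such that each $z\mapsto\cB^z_n$ is an assignment.

\begin{proposition}
\label{pr:Closure}
Let $Z$ be a Borel $G$-space. For $n\in\NN$, let $A_n$ be an assignment from $Z$ to $\cR_n$, and let $P_n$ be an assignment from $Z\times I^n$ to $[0,1]$. There is an assignment of closed algebras $z\mapsto\cB^z$ such that, for all $z$ and $n$, we have $A_n(z)\subseteq\cB^z_n$, and $P_n(z,\bar t)\subseteq D(\cB^z(\bar t))$ for generic $\bar t$.
\end{proposition}

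\begin{proof}
Identify $d\in[0,1]$ with $(0,d)\in\cR_1$. By Theorem \ref{th:Naming}, for every assignment $P$ from $Z\times I^n$ to $[0,1]$ there is an assignment $P^+$ from $Z$ to $\cR_{n+1}$ such that, in any algebra containing $P^+(z)$, we have $P(z,\bar t)\subseteq D(\bar t)$ for generic $\bar t$.

Let $\cB^{z,0}$ be generated by all $A_n(z)$ and $P_n^+(z)$. Given $\cB^{z,j}$, put
\[Q_{j,n}(z,\bar t)=\bigcup\{\Sing(f_{S_{\bar t}}):S\in\cB^{z,j}_{n+2}\},\]
and let $\cB^{z,j+1}$ be generated by $\cB^{z,j}$ and all $Q_{j,n}^+(z)$. The algebras $\cB^z=\bigcup_j\cB^{z,j}$ are as required.
\end{proof}

\subsection{Links and loose endpoints}
In this subsection, $\cB$ is a closed algebra. A \emph{gap} of $\cB$ is a component of $I\setminus\overline D$. An endpoint of a gap is \emph{loose} if it does not belong to $D$. A loose endpoint lies in $I$, and is an accumulation point of $D$.

\begin{remark}
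\label{re:Spread}
Let $U\subseteq I$ be open, with $E(U)\subseteq D$. If $U$ meets a gap, then it contains this gap together with its loose endpoints.
\end{remark}

The following example, which is not used later, shows why loose endpoints must be dealt with.

\begin{example}
Identify $I$ with $\RR$. Consider the action of $\Gamma=\mathbb{Z}[\frac12]$ by translations, and the Denjoy action obtained by blowing up the points of one orbit to intervals. For each action, the relations $y<\gamma x$, $\gamma\in\Gamma$, generate a closed algebra with $D=\{0,1\}$. The two algebras are isomorphic, because the actions are conjugate on every finitely generated subgroup of $\Gamma$. But the actions are not conjugate. For the second one and generic $u$, the orbit $\Gamma u$ accumulates on a Cantor set, and the endpoints of the inserted intervals are loose in $\cB(u)$.
\end{example}

A \emph{link} of $\cB$ is a homeomorphism $\delta:K\to K'$, between intervals with endpoints in $D$, whose extension by $0$ is definable in $\cB$. Note that $\delta(u)\in D(u)$ for generic $u\in K$, and that a link of $\cB$ is a link of every larger algebra. Compositions of links are taken on their natural domains.

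\begin{lemma}
\label{le:Links}
Let $\delta:K\to K'$ be a link.
\begin{enumerate}
\item $\delta^{-1}$ is a link, and a non-empty composition of links is a link.
\item $\delta$ maps $D\cap K$ onto $D\cap K'$. If $K$ meets a gap $J$, then $K$ contains $J$ with its loose endpoints, and $\delta(J)$ is a gap.
\item If $K$ meets a gap $J$, then either $\delta$ fixes $J$ pointwise, or it fixes no point of $J$ and no loose endpoint of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
For increasing links, with the variables restricted to the appropriate intervals, we have generically $x<\delta^{-1}(y)$ iff $\neg(y<\delta(x))$, and $y<\delta'\delta(x)$ iff $\exists x'(x'<\delta(x)\wedge y<\delta'(x'))$. Also,
\[\delta(d)=\sup\{y:\exists x\,(x<d\wedge y<\delta(x))\}\]
for $d\in D\cap K$. Decreasing links are handled in the same way. Together with Remark \ref{re:Spread}, this gives (1) and (2). For (3), apply Remark \ref{re:Spread} to the second open set in (S1), where $f$ is the extension of $\delta$ by $0$.
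\end{proof}

\begin{lemma}
\label{le:Unary}
Let $f:I\to[0,1]$ be definable in $\cB$.
\begin{enumerate}
\item If $x\in[0,1]\setminus D$, then $f(u)\neq x$ for generic $u$.
\item For generic $u$, if $f(u)\notin\overline D$, then there is a link $\delta$ such that $\delta(u)=f(u)$, and $\delta=f$ generically on the domain of $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K$ is an interval with endpoints in $D$, then the supremum and the infimum of $f$ on $K$, taken modulo meager sets, are first-order definable, and so belong to $D$. By (S1), this applies to the components of $U(f)$. Hence, on each such component, $f^+$ is either a constant from $D$ or a link.

(1) If $f=x$ on a non-meager set, then $f^+=x$ on some component of $U(f)$, so $x\in D$.

(2) We can assume that $f^-(u)=f(u)=f^+(u)$, and that $u$ is not on the boundary of $\overline D$. Suppose that $f(u)\notin\overline D$. If $u$ were in the interior of $\overline D$, it would lie in arbitrarily short intervals with endpoints in $D$, and the suprema of $f$ on these would be points of $D$ converging to $f(u)$. So $u$ lies in a gap. By Lemma \ref{le:Monotone}, this gap is contained in a component of $U(f)$. There $f^+$ is not a constant from $D$, so it is a link.
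\end{proof}

The next lemma is the key observation.

\begin{lemma}
\label{le:Loose}
Let $a$ be a loose endpoint of a gap $J$ of $\cB$.
\begin{enumerate}
\item For generic $u\in I$, $|D(u)\cap J|\leq1$.
\item For every $n$ and generic $\bar u\in I^n$, $a$ is a loose endpoint of a gap of $\cB(\bar u)$ contained in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, by Lemma \ref{le:Unary}(2), there are $u$ and links $\delta_1$, $\delta_2$ such that $\delta_1(u)$, $\delta_2(u)$ are distinct points of $J$. By Lemma \ref{le:Links}, the link $\delta=\delta_2\delta_1^{-1}$ is defined at $a$, maps $J$ onto $J$, and has no fixed point in $J\cup\{a\}$. But a fixed-point-free homeomorphism of $J$ is increasing, so $\delta(a)=a$ by continuity, a contradiction.

(2) For generic $u$, we have $a\notin D(u)$ by Lemma \ref{le:Unary}(1), and $a\in\overline D\subseteq\overline{D(u)}$. With (1), this proves the case $n=1$. The rest follows by induction.
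\end{proof}

\subsection{Mobile and inert intervals}
Let $\cA$ be a closed algebra. In this subsection, $D$ refers to $\cA$.

An interval $V$ is \emph{mobile} for $\cA$ if, for some $n$ and non-meagerly many $\bar u\in I^n$, the following holds. For every $\epsilon>0$, there are non-meagerly many $v\in I$ such that some link $\delta$ of $\cA(\bar u,v)$ is defined on $V$, and satisfies
\[0<|\delta(x)-x|<\epsilon\quad\text{for generic }x\in V.\]
An interval $V$ is \emph{inert} for $\cA$ if
\begin{itemize}
\item $D\cap V=\emptyset$,
\item $|D(u)\cap V|\leq1$ for generic $u\in I$,
\item $V$ contains no mobile interval.
\end{itemize}
Let $\Mob(\cA)$ be the union of all mobile intervals, and $\In(\cA)$ the union of all inert ones. Both properties pass to subintervals, so rational intervals suffice. The definitions are $G$-invariant, and use only countable and category quantifiers. Hence these two open sets depend on $\cA$ in a Borel and equivariant way.

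\begin{lemma}
\label{le:Disintegrated}
If $V$ is inert for $\cA$, then $D(\bar u)\cap V\subseteq\bigcup_{i\leq n}D(u_i)$ for every $n$ and generic $\bar u\in I^n$.
\end{lemma}

\begin{proof}
Let $n$ be least for which this fails. Then $n\geq2$, and there is a definable $f:I^n\to[0,1]$ such that $f(\bar u)\in V\setminus\bigcup_iD(u_i)$ for non-meagerly many $\bar u$. Write $\bar u=(\bar w,u,v)$. For generic such $\bar u$, the sets $D(\bar w,u)\cap V$ and $D(\bar w,v)\cap V$ are finite and omit $f(\bar u)$, by minimality of $n$ and inertness. So Lemma \ref{le:Unary}(2) applies to $f(\bar w,u,\cdot)$ in $\cA(\bar w,u)$ at $v$, and to $f(\bar w,\cdot,v)$ in $\cA(\bar w,v)$ at $u$. As there are only countably many rational intervals, we find a box $B\times K\times L$ such that, for generic $(\bar w,u,v)$ in it,
\begin{enumerate}[(a)]
\item $f(\bar w,u,v)\in V$,
\item $f(\bar w,u,\cdot)$ is generically equal on $L$ to a link $\phi_{\bar w,u}$ of $\cA(\bar w,u)$,
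\item $f(\bar w,\cdot,v)$ is generically equal on $K$ to a strictly monotone function.
\end{enumerate}
The map $(\bar w,u)\mapsto\phi_{\bar w,u}|_L$ is Borel, with values in the Polish space of continuous functions on $L$ under locally uniform convergence. So it is continuous on a comeager set.

Take generic $(\bar w,u)\in B\times K$. For generic $u'\in K$,
\[\delta_{u'}=\phi_{\bar w,u'}\circ\phi_{\bar w,u}^{-1}\]
is a link of $\cA(\bar w,u,u')$ defined on $\phi_{\bar w,u}(L)$. By (c), it moves the generic point of this interval. By continuity, it tends to the identity, uniformly on compact subsets of this interval, as $u'\to u$ within a comeager set.

By (a), some rational interval has its closure inside $V\cap\phi_{\bar w,u}(L)$. One and the same rational interval works for non-meagerly many $(\bar w,u)$, and so it is mobile. This contradicts inertness of $V$.
\end{proof}

\begin{lemma}
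\label{le:Automorphisms}
If $V$ is inert for $\cA$, then every increasing homeomorphism $h$ of $V$ extends to an element $\hat h\in G$ such that $\hat hR=R$ for all $R\in\cA$.
\end{lemma}

\begin{proof}
The interval $V$ lies in a gap $J$. Let $\Delta$ be the countable set of restrictions to $V$ of links defined on $J$. It contains the identity. Suppose that $\delta,\delta'\in\Delta$, and $\delta V$ meets $\delta'V$. For generic $u$ in the intersection, $\delta^{-1}(u)$ and $\delta'^{-1}(u)$ belong to $D(u)\cap V$, so they are equal. By Lemma \ref{le:Links}(3), $\delta=\delta'$. Thus the intervals $\delta V$, $\delta\in\Delta$, are pairwise disjoint. Let $O$ be their union. Define $\hat h$ to be $\delta h\delta^{-1}$ on $\delta V$, and the identity outside $O$. This is an increasing bijection of $[0,1]$, so $\hat h\in G$.

By Lemma \ref{le:Unary}(2), for generic $u$ the set $D(u)\cap V$ is $\{\delta^{-1}(u)\}$ if $u\in\delta V$, and is empty if $u\notin O$.

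Let $R\in\cA_n$. It suffices to show that $\bar x\in R$ iff $\hat h\bar x\in R$, for generic $\bar x$. Up to permuting variables, $I^n$ is covered by countably many sets of the form
\[\{(\delta_1s_1,\ldots,\delta_ks_k,\bar w):\bar s\in V^k,\ \bar w\in(I\setminus O)^{n-k}\},\qquad\delta_1,\ldots,\delta_k\in\Delta,\]
and on each of them $\hat h$ acts by applying $h$ to $\bar s$. Fix such a set, take a generic $\bar w\in I^{n-k}$ with entries outside $O$, and put
\[S=\{\bar s\in V^k:(\delta_1s_1,\ldots,\delta_ks_k,\bar w)\in R\}.\]
Fix $i\leq k$ and generic $(s_j)_{j\neq i}$, and let $\bar y$ list $\bar w$ and the points $\delta_js_j$, $j\neq i$. The fiber of $R$ over $\bar y$, in the $i$-th variable, belongs to $\cA(\bar y)_1$, so its components have endpoints in $D(\bar y)$. The link $\delta_i^{-1}$ sends those endpoints that lie in $\delta_iV$ into $D(\bar y)\cap V$. By Lemma \ref{le:Disintegrated} and the previous paragraph, $D(\bar y)\cap V\subseteq\{s_j:j\neq i\}$.

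Consider a chamber of $V^k$, that is, the set of all tuples with distinct entries in a prescribed order. We have shown that the characteristic function of $S$ is generically constant on the generic axis-parallel segment of the chamber, in each direction. By the Kuratowski--Ulam theorem, it is generically constant on every box in the chamber, and so on the whole chamber, which is connected. Since $h$ preserves each chamber, $\bar s\in S$ iff $h\bar s\in S$ for generic $\bar s$.
\end{proof}

\subsection{Tight algebras}
An algebra $\cB$ is \emph{tight} if it is closed and, for every $m\geq0$ and generic $\bar t\in I^m$, the algebra $\cB(\bar t)$ has no loose endpoints. If $\cB$ is tight, then so is $\cB(s)$ for generic $s$.

\begin{proposition}
\label{pr:NoLoose}
Let $\cA\subseteq\cB$ be closed algebras. Suppose that
\begin{enumerate}
\item $E(\Mob(\cA))\cup E(\In(\cA))\subseteq D(\cB)$,
\item $D(\cB)$ is invariant under every $g\in G$ that fixes all members of $\cA$.
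\end{enumerate}
Then $\cB$ has no loose endpoints.
\end{proposition}

\begin{proof}
Here $D$ refers to $\cB$. Suppose that $a$ is a loose endpoint of a gap $J$ of $\cB$.

We first show that $J$ misses $\Mob(\cA)$. Otherwise, by (1) and Remark \ref{re:Spread}, $a$ lies in an interval $V$ that is mobile for $\cA$. Choose a generic $\bar u$ among the tuples that witness this. By Lemma \ref{le:Loose}(2), $a$ is a loose endpoint of a gap $J'$ of $\cB(\bar u)$. Take $\epsilon$ smaller than the length of $J'$, and such that $[a-2\epsilon,a+2\epsilon]\subseteq V$. Choose a generic $v$ among the witnesses for $\epsilon$, with the corresponding link $\delta$. It is also a link of $\cB(\bar u,v)$. By the choice of $\epsilon$, it is increasing, and both $\delta(a)$ and $\delta^{-1}(a)$ are defined and within $\epsilon$ of $a$.

If $\delta(a)\neq a$, these two points lie on opposite sides of $a$, so one of them is in $J'$. Since $a$ is an accumulation point of $D$, Lemma \ref{le:Links}(2) shows that this point is an accumulation point of $D(\bar u,v)$. That contradicts Lemma \ref{le:Loose}(1) for $\cB(\bar u)$. If $\delta(a)=a$, then $\delta$ fixes a loose endpoint of a gap of $\cB(\bar u,v)$. By Lemma \ref{le:Links}(3), it fixes this gap pointwise, which is impossible because it moves the generic point of $V$.

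So $J$ contains no interval mobile for $\cA$. As $\cA\subseteq\cB$, Lemma \ref{le:Loose}(1) now shows that $J$ is inert for $\cA$. By (1) and Remark \ref{re:Spread}, $a$ itself lies in an interval $V$ that is inert for $\cA$. This interval meets $D$, because $a\in\overline D$. By Lemma \ref{le:Automorphisms} and (2), it is then contained in $D$. But $D$ is countable.
\end{proof}

\begin{theorem}
\label{th:Tight}
Let $Z$ be a Borel $G$-space, and let $R^k$ be as in Proposition \ref{pr:Coding}. There is an assignment of tight algebras $z\mapsto\cB^z$ such that $R^k(z)\in\cB^z$ for all $k$ and $z$.
\end{theorem}

\begin{proof}
By Proposition \ref{pr:Closure}, there is an assignment of closed algebras $z\mapsto\cA^z$ with $R^k(z)\in\cA^z$ for all $k$. For $\bar t\in I^n$, put
\[P_n(z,\bar t)=E(\Mob(\cA^z(\bar t)))\cup E(\In(\cA^z(\bar t)))\]
if $\cA^z(\bar t)$ is a closed algebra, and $P_n(z,\bar t)=\emptyset$ otherwise. These are assignments. Proposition \ref{pr:Closure} gives an assignment of closed algebras $\cB^z\supseteq\cA^z$ such that $P_n(z,\bar t)\subseteq D(\cB^z(\bar t))$ for generic $\bar t$.

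Fix $z$ and a generic $\bar t$. We claim that Proposition \ref{pr:NoLoose} applies to $\cA^z(\bar t)\subseteq\cB^z(\bar t)$. Condition (1) holds by construction. Suppose that $g\in G$ fixes all members of $\cA^z(\bar t)$. It fixes the intervals $(0,t_i)$, so $g\bar t=\bar t$. It fixes every $R^k(z)$, so $gz=z$. By equivariance, it maps $D(\cB^z(\bar t))$ onto itself, which is condition (2).
\end{proof}

\section{Classification}

We regard an algebra as a countable many-sorted structure, with sorts $\cB_n$, with the Boolean operations, permutations of variables, addition of dummy variables and projections, and with a constant for the relation $x<y$. An \emph{isomorphism} of algebras is an isomorphism of these abstract structures.

\begin{theorem}
\label{th:Induced}
Let $\Phi:\cB\to\cB'$ be an isomorphism of tight algebras. There is $g\in G$ such that $gR=\Phi(R)$ for all $R\in\cB$.
\end{theorem}

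\begin{proof}
First we treat unary relations. The sets $(0,d)$ are exactly those $S\in\cB_1$ for which $S=\{x:\exists y\,(x<y\wedge S(y))\}$. So $\Phi$ induces an order isomorphism $D(\cB)\to D(\cB')$. There are no loose endpoints, so in both algebras the gaps are exactly the intervals between consecutive definable points. Extending affinely over the gaps, we get an order isomorphism between dense subsets of $[0,1]$, which extends to some $h\in G$. Each member of $\cB_1$ or $\cB'_1$ is a union of intervals with definable endpoints, and $\Phi$ preserves inclusion. Hence $hS=\Phi(S)$ for all $S\in\cB_1$.

Next we add a parameter. Let $s\in I$ be generic, so that $s'=h(s)$ is generic as well. For $R\in\cB_{1+n}$, let $S\in\cB_1$ be the result of projecting out the last $n$ variables. Then
\[R_s\neq\emptyset\iff s\in S\iff s'\in\Phi(S)\iff\Phi(R)_{s'}\neq\emptyset.\]
All the operations commute with generic fibers, so $R_s\mapsto\Phi(R)_{s'}$ is a well-defined isomorphism between the tight algebras $\cB(s)$ and $\cB'(s')$. It extends $\Phi$, and maps $(0,s)$ to $(0,s')$. We are free to choose $s$ in any given interval, or $s'$ in any given interval.

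We repeat this step infinitely many times, going back and forth. This gives sequences $(s_j)$, $(s'_j)$, both dense in $I$, and an increasing sequence of isomorphisms $\Phi_j\supseteq\Phi$ between tight algebras, such that $\Phi_j$ maps $(0,s_i)$ to $(0,s'_i)$ for $i\leq j$. The map $s_j\mapsto s'_j$ preserves the order, so it extends to some $g\in G$.

Let $R\in\cB_n$, and let $B\subseteq I^n$ be a box with endpoints among the $s_i$. For large $j$, we have $\Phi_j(B)=gB$, so $B\subseteq R$ iff $gB\subseteq\Phi(R)$. The boxes $B$ form a base of $I^n$, and so do the boxes $gB$. Thus $gR=\Phi(R)$.
\end{proof}

\begin{theorem}
\label{th:Main}
The orbit equivalence relation of every Borel $G$-space is classifiable by countable structures.
\end{theorem}

\begin{proof}
Let $Z$ be a Borel $G$-space, and let $R^k$, $\cB^z$ be as in Theorem \ref{th:Tight}. Let $M(z)$ be the algebra $\cB^z$, expanded by constants for the relations $R^k(z)$. We view it as a one-sorted relational structure on the disjoint union of its sorts. By the Lusin--Novikov theorem, its universe has a Borel injective enumeration, so we can regard $M$ as a Borel map into structures on $\NN$.

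If $z'=gz$, then $R\mapsto gR$ is an isomorphism of $M(z)$ and $M(z')$. Conversely, by Theorem \ref{th:Induced}, any isomorphism of $M(z)$ and $M(z')$ is induced by some $g\in G$. Then $R^k(gz)=gR^k(z)=R^k(z')$ for all $k$, so $gz=z'$.
\end{proof}

By a \emph{finite graph} we mean a compact polyhedron of dimension at most one. The case $X=[0,1]$ of the next corollary is Hjorth's conjecture.

\begin{corollary}
\label{co:Graphs}
Let $X$ be a finite graph. Let $H$ be a closed subgroup of $\Homeo(X)$, or a quotient of such a subgroup by a closed normal subgroup. Then the orbit equivalence relation of every Borel action of $H$ on a standard Borel space is classifiable by countable structures. In particular, $H$ has no turbulent action.
\end{corollary}

\begin{proof}
Call a Polish group \emph{good} if all its Borel actions are classifiable by countable structures. Clearly, quotients of good groups are good. So are closed subgroups, by the Mackey--Hjorth extension theorem \cite[Theorem 3.5.2]{Gao}, according to which every orbit equivalence relation of a closed subgroup is Borel reducible to one of the ambient group.

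Suppose that $K=\bigcup_{i\leq m}K_0k_i$, where $K_0$ is a good closed subgroup of $K$. Let $Z$ be a Borel $K$-space, and let $M$ classify its $K_0$-orbits. The $K$-orbit of $z$ is determined by, and determines, the finite set of isomorphism types of $M(k_iz)$, $i\leq m$. This set is coded by the disjoint union of infinitely many copies of each $M(k_iz)$, with an equivalence relation marking the copies. So $K$ is good.

The group $G^m$ is isomorphic to the stabilizer in $G$ of $m-1$ points of $I$. The group $\Homeo^+(S^1)$ is a quotient of the centralizer of $x\mapsto x+1$ in $\Homeo^+(\RR)\cong G$. By Theorem \ref{th:Main}, finite products of copies of $G$ and $\Homeo^+(S^1)$ are good. Now remove from $X$ the finitely many points that have no neighborhood homeomorphic to $\RR$. What remains is a finite disjoint union of open arcs and circles. The homeomorphisms of $X$ that fix the removed points, and preserve each of these components with its orientation, form a closed subgroup of finite index, which is such a product. Hence $\Homeo(X)$ is good, and so is $H$.

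The last claim follows from Hjorth's theorem that turbulent actions are not classifiable by countable structures \cite{Hj}.
\end{proof}

For example, the Banach space $c_0$ acts turbulently on $\RR^\NN$ by translations \cite{Hj}, so it is not a quotient of a closed subgroup of $\Homeo([0,1])$.

Finally, we return to compact structures. Let $L$ be a countable relational signature. The $L$-structures on a compact metrizable space $X$, with all relations closed, form a Polish space, namely the product over $R\in L$ of the hyperspaces of the appropriate powers of $X$. Topological isomorphism is the orbit equivalence relation of the natural action of $\Homeo(X)$ on it. Continuous maps are coded by their graphs. Thus we get:

\begin{corollary}
\label{co:Compact}
Let $X$ be a finite graph. For every countable signature $L$, topological isomorphism of compact $L$-structures with universe $X$ is classifiable by countable structures. In particular, so is topological conjugacy of actions of a given countable semigroup on $X$ by continuous maps.
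\end{corollary}

\begin{remark}
The upper bound is exact: by \cite{Hj}, closed subsets of the ordered arc are already as hard to classify as countable graphs. The restriction on the dimension is also necessary. Combining Corollary \ref{co:Graphs} with \cite{Pe}, for a closed smooth manifold $X$, all Borel actions of $\Homeo(X)$ are classifiable by countable structures iff $\dim X\leq1$.
\end{remark}

\end{document}
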